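\documentclass[11pt, oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remi}[thm]{Reminder}
\numberwithin{equation}{section}

\newcommand{\fA}{\mathfrak{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\coh}{\mathrm{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Triply ramified covers over number fields]
{Theta characteristics and triply ramified covers over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the curves over a number field $k$ that have a $k$-morphism to the projective line with all ramification indices equal to $1$ or $3$. They are exactly the curves whose canonical bundle is a square in the Picard group. The morphism can be chosen with $3$-cycles as branch cycles, and with both arithmetic and geometric monodromy group alternating. The same holds over every field containing a real closed or a $p$-adic field. Along the way we show that, over these fields, every square class of rational differentials on a curve contains an exact differential.
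\end{abstract}

\maketitle

\section{Introduction}

A general map from a curve to the projective line in characteristic zero has transpositions as branch cycles, and such maps exist over the field of definition of the curve. Maps whose branch cycles are $3$-cycles play the same role for the alternating groups, but they are special, and it is much harder to find them over a given field.

The problem is the following. Let $X$ be a smooth projective geometrically connected curve over a field $k$ of characteristic zero. A \emph{cover} is a finite $k$-morphism $f:X\to\PP^1_k$. It is \emph{odd} if all its ramification indices are odd, and \emph{triply ramified} if they all equal $1$ or $3$. Which curves have an odd cover, and which have a triply ramified one?

Over $\mathbf C$, Fried, Klassen and Kopeliovich \cite{FKK} constructed triply ramified covers for all but finitely many elliptic curves, and Schr\"oer \cite{Sch} did so for large families in every genus. Artebani and Pirola \cite{AP} proved that every complex curve has an odd cover. A general complex curve has a triply ramified one \cite{AP,FMNP}. The case of an arbitrary curve is recorded as an open problem by Kedlaya, Litt and Witaszek \cite[\S5]{KLW}.

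The question over non-closed fields is raised in the introduction of \cite{Sch}. For $X=\PP^1$, Mestre \cite{Mes} built triply ramified covers over $\QQ$ in order to realise the double covers of the alternating groups. Fried \cite[\S1.2]{Fri} considered whether every curve over $\QQ$ has an odd cover with arithmetic and geometric monodromy group $\fA_n$. He found curves of every positive even genus with no odd cover over $\QQ$ at all. The known obstruction is that an odd cover yields a \emph{theta characteristic}, by which we mean a line bundle $L$ on $X$ itself with $L^{\otimes2}\simeq\Omega_X$; see \cite{Ser} and \cite[\S3]{KLW}. In characteristic $2$ there are further obstructions: \cite[\S1]{KLW} gives an elliptic curve over a perfect field with no separable odd cover.

We show that over number fields there is no further obstruction. Recall that the $u$-invariant of a field $K$ is the supremum $u(K)$ of the dimensions of its anisotropic quadratic forms. Our results hold for all fields $k$ with the following property:
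\begin{equation}\tag{U}\label{U}
\text{every finite subset of $k$ lies in a subfield $k_0$ with } u\bigl(k_0(\sqrt{-1})\bigr)<\infty .
\end{equation}
These include the algebraic extensions of $\QQ$ and all fields containing a real closed or a $p$-adic field, see Reminder~\ref{ufields}.

\begin{thm}\label{main}
Let $k$ be a number field, or more generally a field of characteristic zero satisfying \eqref{U}. For a smooth projective geometrically connected curve $X$ over $k$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X$ has a theta characteristic;
\item $X$ has an odd cover;
\item $X$ has a triply ramified cover;
\item for infinitely many $n$, the curve $X$ has a cover of degree $n$ whose branch cycles are $3$-cycles and whose arithmetic and geometric monodromy groups both equal $\fA_n$.
\end{enumerate}
For any theta characteristic $L$, the covers $f$ in (iv) can be chosen with $\cO_X(\frac12\dv df)\simeq L$. Conditions (ii), (iii) and (iv) are equivalent over every field of characteristic zero.
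\end{thm}

For instance, every genus one curve and every smooth plane curve of odd degree over $\QQ$ has a triply ramified cover over $\QQ$, see Corollary~\ref{examples}.

We start from the observation, used in \cite{AP} and \cite[\S3]{BP}, that an odd cover is a primitive of $s^2$, where $s$ is a rational section of a theta characteristic. Once the possible poles of $s$ are fixed, the exactness of $s^2$ is a finite system of quadratic equations on an infinite-dimensional space. Such a system is easily solved if $u(k)$ is finite. Two difficulties remain. Over $\QQ$, or any other field with an ordering, the number of variables does not guarantee a solution. Moreover, the solutions found in this way have poles of high order, so the covers are not triply ramified.

\subsubsection*{Exact differentials in a square class}
The first difficulty is resolved by the following result, which applies to all differentials.

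\begin{thm}\label{exact}
Let $X$ be a smooth projective geometrically connected curve over a field $k$ of characteristic zero, and let $\eta$ be a nonzero rational differential on $X$.
\begin{enumerate}
\item There is $f\in k(X)$ such that $df/\eta$ is a nonzero sum of squares in $k(X)$.
\item If $k$ satisfies \eqref{U}, there is $f\in k(X)$ such that $df/\eta$ is a nonzero square in $k(X)$.
\end{enumerate}
\end{thm}

In Section~\ref{sec:sos} we prove (1) by writing down $f$. The formula rests on the log-concavity of the product of all the derivatives of a real polynomial. In Section~\ref{sec:squares} we deduce (2) by a descent from $k(\sqrt{-1})$ that halves the number of squares.

\subsubsection*{From odd to triple ramification}
The second difficulty is treated in Section~\ref{sec:triple}. From one odd cover we obtain two sections $s_1,s_2$, with disjoint sets of poles, such that all the products $s_is_j$ are exact. Their primitives form a symmetric $2\times2$ matrix, and inverting this matrix removes the poles of high order. Only linear equations are solved in this step, so it works over any field of characteristic zero.

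Hypothesis \eqref{U} is used only in Section~\ref{sec:squares}, and we do not prove that (i) implies (ii) without it. We give no bound on the least degree of the covers.

\section{Preliminaries}

\subsection{Notation}
Throughout, $k$ is a field of characteristic zero with algebraic closure $\overline k$, and $X$ is a smooth projective geometrically connected curve over $k$ with function field $F$. We identify covers with elements of $F\setminus k$. A rational differential is \emph{exact} if it equals $df$ for some $f\in F$. The arithmetic and geometric monodromy groups of a cover $f$ are the Galois groups of the Galois closures of $F/k(f)$ and of $\overline k(X)/\overline k(f)$.

\subsection{Odd covers and theta characteristics}\label{sec:theta}
If a cover $f$ has ramification index $e$ at $P$, then
\begin{equation}\label{orddf}
\ord_P(df)=\begin{cases} e-1&\text{if } f(P)\neq\infty,\\ -e-1&\text{if } f(P)=\infty.\end{cases}
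\end{equation}
So $f$ is odd if and only if $\dv(df)$ is divisible by $2$.

A theta characteristic $L$ is always given with an isomorphism $L^{\otimes 2}\simeq\Omega_X$, so that the product of two rational sections of $L$ is a rational differential. If $s\neq0$ is a rational section of $L$ and $df=s^2$, then $f$ is an odd cover and $\cO_X(\frac12\dv df)\simeq L$. Conversely, if $f$ is odd, then $\cO_X(\frac12\dv df)$ is a theta characteristic via $1\otimes1\mapsto df$, and $df$ is the square of its rational section~$1$.

\subsection{Discriminants}
The discriminant of a finite \'etale algebra over a field is the square class of the determinant of its trace form. For a reduced effective divisor $E$ on $X$, we write $\disc(E)\in k^\times/k^{\times2}$ for the discriminant of its coordinate ring. The arithmetic monodromy group of a cover $f$ of degree $n$ lies in $\fA_n$ if and only if $F/k(f)$ has trivial discriminant.

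\begin{lem}\label{disc}
Let $f$ be an odd cover. The discriminant of $F/k(f)$ comes from a class $\delta(f)\in k^\times/k^{\times2}$. If all the ramification indices above a point $t_0\in\PP^1(k)$ are perfect squares, then $\delta(f)$ is the discriminant of the reduced fibre of $f$ above $t_0$.
\end{lem}

\begin{proof}
At a closed point of the affine line, the valuation of the discriminant is congruent modulo $2$ to an integer combination of the even numbers $e-1$. Hence the discriminant is a constant times a square.

Let $t$ be a uniformiser at $t_0$. Then $F\otimes_{k(f)}k((t))$ is the product, over the points $P$ above $t_0$, of fields $k(P)((t))[z]/(z^{e}-\alpha t)$, where $\alpha\in k(P)^\times$ and $e$ is the ramification index at $P$. The polynomial $z^e-\alpha t$ has discriminant
\[
(-1)^{e(e-1)/2}\,e^e\,(-\alpha t)^{e-1}.
\]
This is a square, since $e$ is an odd square and so $e\equiv1\pmod 8$. By the formula for discriminants in a tower, the factor at $P$ has discriminant $\disc(P)^e=\disc(P)$ over $k((t))$. The result follows because $k^\times/k^{\times2}$ injects into the square class group of $k((t))$.
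\end{proof}

\subsection{De Rham classes}
For a nonempty affine open subset $U\subset X$, set
\[
\coh(U)=\Omega_X(U)/d\cO_X(U).
\]
This is the first de Rham cohomology group of $U$, and it has finite dimension over $k$. We write $[\omega]$ for the class of $\omega$.

\begin{lem}\label{indep}
Let $\omega_1,\dots,\omega_m$ be rational differentials that are linearly independent over $k$. Let $I\subseteq\cO_X(U)$ be a nonzero ideal with $I\omega_j\subseteq\Omega_X(U)$ for all $j$. Then the map
\[
I\longrightarrow\coh(U)^m,\qquad a\longmapsto([a\omega_1],\dots,[a\omega_m])
\]
is surjective.
\end{lem}

\begin{proof}
The submodule $I\omega_1$ of $\Omega_X(U)$ is defined by vanishing conditions at finitely many points. A given $\alpha\in\Omega_X(U)$ has a primitive in the completed local ring at each of them. The Chinese remainder theorem therefore gives $\varphi\in\cO_X(U)$ with $\alpha-d\varphi\in I\omega_1$. So the first component of the map is surjective, which proves the case $m=1$.

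For $m>1$, it remains to prescribe the other components while keeping $[a\omega_1]=0$. Put $y_j=\omega_j/\omega_1$. The functions $1,y_2,\dots,y_m$ are linearly independent over $k$, hence so are $dy_2,\dots,dy_m$. Choose a nonzero ideal $J\subseteq\cO_X(U)$ so small that
\[
dJ\subseteq I\omega_1,\qquad Jy_j\subseteq\cO_X(U),\qquad J\,dy_j\subseteq\Omega_X(U)\qquad(2\le j\le m).
\]
For $\varphi\in J$, the element $a=d\varphi/\omega_1$ lies in $I$ and satisfies
\[
[a\omega_1]=0,\qquad [a\omega_j]=[y_j\,d\varphi]=-[\varphi\,dy_j]\qquad(2\le j\le m).
\]
We conclude by induction, applied to $J$ and $dy_2,\dots,dy_m$.
\end{proof}

\subsection{Quadratic maps}
Let $V$ and $H$ be vector spaces over a field $K$ of characteristic zero, with $H$ of finite dimension. A \emph{quadratic map} $Q:V\to H$ is a map $Q(v)=B(v,v)$ with $B$ symmetric and bilinear. A subspace is \emph{totally isotropic} if $Q$, or equivalently $B$, vanishes on it. The next lemma is a qualitative form of a standard argument, cf.\ \cite{Leep84}.

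\begin{lem}\label{systems}
If $u(K)<\infty$ and $V$ has infinite dimension, then every quadratic map $V\to H$ has a totally isotropic subspace of infinite dimension.
\end{lem}

\begin{proof}
Treating the coordinates of $H$ one after the other, we may assume $H=K$. Let $W$ be totally isotropic of finite dimension. A complement of $W$ in $W^\perp$ has infinite dimension, so it contains a nonzero isotropic vector. Adding this vector to $W$ gives a larger totally isotropic subspace. Repeat this and take the union.
\end{proof}

\begin{remi}\label{ufields}
The following fields satisfy \eqref{U}.
\begin{itemize}
\item Algebraic extensions of $\QQ$, since a totally imaginary number field has $u$-invariant $4$ by the Hasse--Minkowski theorem.
\item Fields containing a real closed field, and in particular algebraically closed fields of characteristic zero. Indeed, by the Tsen--Lang theorem, a field of transcendence degree $r$ over an algebraically closed field has $u$-invariant at most $2^r$.
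\item Fields containing $\QQ_p$, since a finitely generated extension of $\QQ_p$ of transcendence degree $r$ has $u$-invariant $2^{r+2}$ by Leep's theorem \cite{Leep13}.
\end{itemize}
\end{remi}

\section{Derivatives that are sums of squares}\label{sec:sos}

Fix $x\in F\setminus k$ and write $\varphi'=d\varphi/dx$ for $\varphi\in F$. To a polynomial $\Pi\in k[T]$ of degree $n\geq1$ we attach the elements
\begin{equation}\label{gamma}
\lambda_i=\frac{\Pi^{(i+1)}(x)}{\Pi^{(i)}(x)}\quad(0\le i\le n),\qquad
\gamma=-(\lambda_0+\dots+\lambda_{n-1})
\end{equation}
of $F$. Note that $\lambda_n=0$ and $\lambda_{n-1}\neq0$. The following theorem is an explicit form of Theorem~\ref{exact}(1), which is obtained by writing $\eta=h\,dx$.

\begin{thm}\label{sos}
Let $h\in F^\times$. There are a nonconstant polynomial $\Pi\in k[T]$ and an odd integer $N>0$ such that, for $f=h\gamma^N$, the element $f'/h$ is a nonzero sum of squares in $F$.
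\end{thm}

We shall prove that $f'/h$ is positive in every ordering of $F$, using the following standard facts.

\begin{remi}[{see \cite[Chapters 1 and 2]{BCR}}]\label{real}
By Artin's theorem, an element of a field of characteristic zero that is positive in every ordering is a sum of squares. This includes the case of a field with no ordering.

Let $R$ be a real closed field. Continuous semialgebraic functions on an interval of $R$ satisfy the intermediate value theorem, and differentiable ones satisfy the mean value theorem. Let $G\in R[T][Y]$, and suppose that its leading coefficient and its discriminant in $Y$ have no zero on an open interval. Then the roots of $G(t,Y)$ in $R$ are given, on this interval, by smooth semialgebraic functions of $t$.
\end{remi}

Given an ordering of $F$, we denote the corresponding real closure by $R$ and set
\[
M=\max_i|\lambda_i|>0,\qquad r=\frac1{4M},\qquad J=[x,x+r]\subset R .
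\]
As in Thom's lemma, the point of \eqref{gamma} is to use all the derivatives of $\Pi$ together.

\begin{lem}\label{concave}
In every ordering of $F$, the following hold.
\begin{enumerate}
\item One has $|\gamma|\le nM$ and $\gamma'\geq M^2/(2n)$.
\item The polynomial $\Pi$ has no zero in $[x-2r,x+2r]$. If $p\in k[T]$ divides $\Pi$, then $2^{-n}\le|p(t)/p(x)|\le2^n$ for all $t\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
The bound on $|\gamma|$ is clear. From $\lambda_i'=\lambda_i(\lambda_{i+1}-\lambda_i)$ and $\lambda_n=0$ we get
\[
\gamma'=\sum_{i=0}^{n-1}(\lambda_i^2-\lambda_i\lambda_{i+1})
=\frac12\lambda_0^2+\frac12\sum_{i=0}^{n-1}(\lambda_i-\lambda_{i+1})^2 .
\]
Each $\lambda_j$ is a sum of at most $n$ of the differences $\lambda_i-\lambda_{i+1}$. The Cauchy--Schwarz inequality gives $\lambda_j^2\le 2n\gamma'$, which proves (1).

For $z\in R(\sqrt{-1})$, Taylor's formula reads
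\[
\frac{\Pi(x+z)}{\Pi(x)}=1+\sum_{j=1}^n\lambda_0\cdots\lambda_{j-1}\frac{z^j}{j!}.
\]
If $|z|\le2r$, the sum has absolute value at most $\sum_{j=1}^n2^{-j}<1$. So every root $\alpha$ of $\Pi$ in $R(\sqrt{-1})$ satisfies $|x-\alpha|>2r$. Hence $\frac12\le|t-\alpha|/|x-\alpha|\le2$ for $t\in J$. Multiplying over the roots of $p$ gives (2).
\end{proof}

The next lemma bounds the variation of an algebraic function on $J$, independently of the ordering.

\begin{lem}\label{harnack}
Let $G=\sum_{j=0}^dp_j(T)Y^j\in k[T,Y]$ with $d\ge1$ and $p_0\neq0$, and assume that every nonzero $p_j$ divides $\Pi$. Fix an ordering of $F$. If $y:J\to R$ is a continuous semialgebraic function with $G(t,y(t))=0$, then $y$ does not vanish, and
\[
|y(t_1)|\le(4^nd)^{2d^2}\,|y(t_2)|\qquad\text{for all }t_1,t_2\in J .
\]
\end{lem}

\begin{proof}
The function $y$ does not vanish because $p_0$ has no zero on $J$. For $t\in J$, the largest of the numbers $|p_j(t)y(t)^j|$ is at most $d$ times the second largest. So there are indices $i<j$, with $p_i$ and $p_j$ nonzero, such that
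\[
d^{-1}\le\frac{|p_j(t)y(t)^j|}{|p_i(t)y(t)^i|}\le d .
\]
Put $A=4^nd$ and $c_{ij}=|p_i(x)/p_j(x)|^{1/(j-i)}$. Lemma~\ref{concave}(2) gives $|y(t)|\in[c_{ij}/A,\,Ac_{ij}]$.

Thus the set $|y|(J)$, which is an interval, is covered by at most $d^2$ intervals of this form. Let $\rho=|y(t_1)/y(t_2)|$, and assume $\rho\geq1$. The $d^2+1$ elements $\rho^{l/d^2}|y(t_2)|$, for $0\le l\le d^2$, lie in $|y|(J)$. Two of them lie in the same interval of the covering, so $\rho^{1/d^2}\le A^2$.
\end{proof}

\begin{lem}\label{logder}
Let $h\in F^\times$. There are a nonconstant polynomial $\Pi\in k[T]$ and a positive integer $C$ such that $|h'/h|\le CM$ in every ordering of $F$.
\end{lem}

\begin{proof}
Put $\ell=h'/h$. We may assume $\ell\neq0$. Let $G_h,G_\ell\in k[T,Y]$ be irreducible polynomials with $G_h(x,h)=G_\ell(x,\ell)=0$, viewed as polynomials in $Y$. They have positive degrees and nonzero constant terms. Choose a nonconstant $\Pi$ that is divisible by all their nonzero coefficients and by the discriminant of $G_h$. Let $C_0$ be the larger of the constants that Lemma~\ref{harnack} attaches to $G_h$ and $G_\ell$.

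Fix an ordering of $F$. By Lemma~\ref{concave}(2) and Reminder~\ref{real}, there is a smooth semialgebraic function $\tilde h$ on an open interval containing $J$, with $G_h(t,\tilde h(t))=0$ and $\tilde h(x)=h$. It does not vanish on $J$, and its logarithmic derivative is
\[
\tilde\ell(t)=\Theta(t,\tilde h(t)),\qquad\text{where }\ \Theta=-\frac{\partial_TG_h}{Y\,\partial_YG_h}.
\]
Differentiating $G_h(x,h)=0$ in $F$ gives $\ell=\Theta(x,h)=\tilde\ell(x)$. Multiply $G_\ell(T,\Theta)$ by a power of $Y\partial_YG_h$ so as to obtain a polynomial. This polynomial vanishes at $(x,h)$, so it is divisible by $G_h$. It follows that $G_\ell(t,\tilde\ell(t))=0$ on $J$. Hence Lemma~\ref{harnack} applies to both $\tilde h$ and $\tilde\ell$.

Since $\tilde h$ has constant sign on $J$, the mean value theorem gives $\xi\in J$ with
\[
r\,|\tilde\ell(\xi)\tilde h(\xi)|=|\tilde h(x+r)-\tilde h(x)|\le C_0|\tilde h(\xi)| .
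\]
Therefore $|\ell|=|\tilde\ell(x)|\le C_0|\tilde\ell(\xi)|\le C_0^2/r=4C_0^2M$, and we may take $C=4C_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sos}]
Take $\Pi$ and $C$ as in Lemma~\ref{logder}, and let $N>2n^2C$ be odd. For $f=h\gamma^N$ we have
\[
f'/h=\gamma^{N-1}\bigl(N\gamma'+\gamma\,h'/h\bigr).
\]
The function $-\gamma$ is the logarithmic derivative of a nonconstant polynomial in $x$, so $\gamma$ and $\gamma'$ are nonzero. Hence $f'/h$ vanishes for at most one value of $N$, which we avoid. The factor $\gamma^{N-1}$ is a nonzero square. By Lemmas~\ref{concave} and~\ref{logder}, in every ordering of $F$ the other factor is at least
\[
\Bigl(\frac N{2n}-nC\Bigr)M^2>0 .
\]
By Artin's theorem, $f'/h$ is a sum of squares.
\end{proof}

\section{From sums of squares to squares}\label{sec:squares}

This section proves Theorem~\ref{exact}(2). We first record what that statement says about ramification.

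\begin{cor}\label{even}
Assume that $k$ satisfies \eqref{U}, and let $D$ be a reduced effective divisor on $X$, possibly zero. There is a cover whose points of even ramification index are exactly the points of $D$ if and only if $\Omega_X(-D)$ is a square in $\Pic(X)$.
\end{cor}

\begin{proof}
By \eqref{orddf}, a cover $f$ has this property if and only if $\dv(df)\equiv D\pmod2$. The bundle $\Omega_X(-D)$ is a square if and only if some nonzero rational differential $\eta$ has $\dv(\eta)\equiv D\pmod 2$. By Theorem~\ref{exact}(2), such an $\eta$ may be taken exact.
\end{proof}

For a quadratic map $Q:V\to H$, we write $Q\perp Q$ for the quadratic map $(v,w)\mapsto Q(v)+Q(w)$ on $V\oplus V$. The descent step is the following lemma.

\begin{lem}\label{halving}
Assume that $u(k(\sqrt{-1}))<\infty$, and let $Q:V\to H$ be a quadratic map over $k$. If $Q\perp Q$ has a totally isotropic subspace of infinite dimension, then so does $Q$.
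\end{lem}

\begin{proof}
The space $V$ has infinite dimension, so Lemma~\ref{systems} applies if $-1$ is a square in $k$. Otherwise let $K=k(i)$ with $i^2=-1$. Extend the bilinear map $B$ of $Q$ to a $K$-bilinear map on $V_K=V\otimes_kK$, and denote conjugation on $V_K$ by a bar.

Let $\Lambda\subseteq V\oplus V$ be totally isotropic of infinite dimension. We choose nonzero pairs $(v_j,w_j)\in\Lambda$, for $j\geq1$, one at a time. Let $W_j$ be the span of the $v_l$ and $w_l$ with $l<j$, and fix a complement of $W_j$ in $V$. We require $v_j$ and $w_j$ to lie in this complement and to be orthogonal to $W_j$. These are finitely many linear conditions on $\Lambda$, so they can be met.

The vectors $z_j=v_j+iw_j$ are linearly independent over $K$, because $z_j\notin W_j\otimes_kK$. They satisfy $B(z_j,\overline{z_l})=0$ for $j\neq l$, and
\[
B(z_j,\overline{z_j})=Q(v_j)+Q(w_j)=0 .
\]
So their $K$-span $Z$ has infinite dimension and satisfies $B(Z,\overline Z)=0$. By Lemma~\ref{systems} over $K$, there is a $K$-subspace $Z_0\subseteq Z$ of infinite dimension with $B(Z_0,Z_0)=0$. Then $B$ vanishes on $Z_0+\overline{Z_0}$. This subspace is stable under conjugation, so it is obtained by extension of scalars from a subspace of $V$. The latter is totally isotropic of infinite dimension.
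\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}(2)]
The pair $(X,\eta)$ descends to a finitely generated subfield of $k$. By \eqref{U}, we may therefore assume that $u(k(\sqrt{-1}))<\infty$. Theorem~\ref{sos} gives a nonconstant $f\in F$ with
\[
df=(a_1^2+\dots+a_{2^m}^2)\,\eta
\]
for some $m\geq0$ and $a_j\in F$. Let $U$ be a nonempty affine open subset on which $f$, $\eta$ and the $a_j$ are regular. Consider the quadratic map
\[
Q:\cO_X(U)\longrightarrow\coh(U),\qquad a\longmapsto[a^2\eta].
\]
For $p\in k[T]$, the orthogonal sum of $2^m$ copies of $Q$ sends the vector $p(f)\cdot(a_1,\dots,a_{2^m})$ to $[p(f)^2df]=0$. These vectors form a space of infinite dimension. Applying Lemma~\ref{halving} $m$ times, we find a nonzero $a\in\cO_X(U)$ with $Q(a)=0$. This says that $a^2\eta$ is exact.
\end{proof}

\begin{rem}
In odd characteristic $p$, the analogue of Theorem~\ref{exact}(2) holds over every field for a simple reason: if $\eta=h\,dx$, then $d(xh^p)=h^{p-1}\eta$.
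\end{rem}

\section{From odd to triple ramification}\label{sec:triple}

In this section $k$ is an arbitrary field of characteristic zero.

\begin{thm}\label{triple}
Let $L$ be a theta characteristic on $X$. Suppose that there is a cover $f_0$ with $df_0=\sigma^2$ for a rational section $\sigma$ of $L$. Then there are covers $f$ of arbitrarily large degree $n$ such that:
\begin{enumerate}
\item $df$ is the square of a rational section of $L$;
\item every branch cycle of $f$ is a $3$-cycle;
\item the arithmetic and geometric monodromy groups of $f$ both equal $\fA_n$.
\end{enumerate}
\end{thm}

We keep $L$, $f_0$ and $\sigma$ fixed for the rest of the section. The first lemma uses $f_0$ to produce many sections with exact square.

\begin{lem}\label{approx}
Let $t_0\in k$ be a point over which $f_0$ is unramified. Set $E=f_0^{-1}(t_0)$, $U=X\setminus E$ and $V=L(U)$. Let $v_0\in V$, let $I\subseteq\cO_X(U)$ be a nonzero ideal, and let $\tau$ be a rational section of $L$ that does not lie in $V$. For every sufficiently large $N$, there is $s\in v_0+IV$ such that $s^2$ and $(s-v_0)\tau$ are exact and $s$ has a pole of order exactly $N$ at every point of $E$.
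\end{lem}

\begin{proof}
After shrinking $I$, we may assume that $IV\tau\subseteq\Omega_X(U)$. The function $y=1/(f_0-t_0)$ is regular on $U$, and $(y\sigma)^2=-dy$. Hence $\Lambda=k[y]\,y\sigma$ is a subspace of $V$ of infinite dimension, and the product of any two of its elements is exact.

Let $e_1,\dots,e_m$ be a basis of $\coh(U)$. Since $IV$ has finite codimension in $V$, there are linearly independent $\mu_1,\dots,\mu_m\in\Lambda\cap IV$ with $[\mu_j\tau]=0$ for all $j$. As $\tau\notin V$, the sections $\tau,\mu_1,\dots,\mu_m$ are linearly independent. Apply Lemma~\ref{indep}, with the unit ideal, to their products with a fixed nonzero element of $IV$. It shows that the map
\[
IV\longrightarrow\coh(U)^{m+1},\qquad w\longmapsto([w\tau],[w\mu_1],\dots,[w\mu_m])
\]
is surjective. Choose a subspace $W\subseteq IV$ of finite dimension on which it is still surjective.

Let $N$ exceed the pole orders along $E$ of $v_0$, of the $\mu_j$ and of all elements of $W$. If $N$ is large enough, the Riemann--Roch theorem gives $w_N\in IV$ with a pole of order exactly $N$ at every point of $E$. Choose $w\in W$ so that $v=v_0+w_N+w$ satisfies
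\[
[(v-v_0)\tau]=0,\qquad[v\mu_j]=e_j\quad(1\le j\le m).
\]
Write $[v^2]=-2\sum_j\beta_je_j$ with $\beta_j\in k$, and put $s=v+\sum_j\beta_j\mu_j$. Then
\[
[s^2]=[v^2]+2\sum_j\beta_je_j=0,\qquad[(s-v_0)\tau]=0 .
\]
Along $E$, the section $s$ has the same pole orders as $w_N$.
\end{proof}

Fix two distinct points of $k$ over which $f_0$ is unramified, and let $E_1$ and $E_2$ be the fibres above them. Set $U_i=X\setminus E_i$.

\begin{lem}\label{pair}
There are rational sections $s_1,s_2$ of $L$ and integers $N_1,N_2\geq2$, with $N_1$ as large as we wish, such that:
\begin{enumerate}[label=(\alph*)]
\item $s_1^2=da$, $s_1s_2=db$ and $s_2^2=dc$ for some $a,b,c\in F$;
\item the pair $(\ord_Ps_1,\ord_Ps_2)$ equals $(-N_1,0)$ for $P\in E_1$ and $(0,-N_2)$ for $P\in E_2$, and has minimum $0$ at every other point;
\item $2N_1-1$ and $2N_2-1$ are perfect squares;
\item $\overline k(a,s_2/s_1)=\overline k(X)$.
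\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma~\ref{approx} to $E_1$, taking for $v_0$ a section with no zero on $E_2$, for $I$ the ideal of $E_2$, and any $\tau\notin L(U_1)$. We obtain $s_1\in L(U_1)$ with $s_1^2=da$, with no zero on $E_2$, and with poles of order $N_1$ along $E_1$. We choose $N_1\geq 2$ large and such that $2N_1-1$ is a square.

Let $\Sigma\subset U_2$ be the set of zeros and poles of $s_1$. Choose a fibre $Z$ of $a$, above a point of $k$, that is unramified and disjoint from $E_2$. It is also disjoint from $\Sigma$. As $k$ is infinite, the coordinate ring of $Z$ has a generator $\theta$ as a $k$-algebra. By the approximation theorem for the Dedekind domain $\cO_X(U_2)$, there is $\varphi\in F$, regular on $U_2\setminus\Sigma$, with
\[
\ord_P\varphi=\ord_Ps_1+1\quad(P\in\Sigma),\qquad (d\varphi/da)|_Z=\theta .
\]
The prescribed orders are nonzero because $N_1\geq2$. Hence $\ord_P(d\varphi)=\ord_Ps_1$ for $P\in\Sigma$. So $v_0=d\varphi/s_1$ lies in $L(U_2)$, has no zero on $\Sigma$, and satisfies $(v_0/s_1)|_Z=\theta$.

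Now apply Lemma~\ref{approx} to $E_2$, with this $v_0$, with $I$ the ideal of $\Sigma\cup Z$, and with $\tau=s_1$. We obtain a section $s_2$ with poles of order $N_2\geq2$ along $E_2$, where we choose $2N_2-1$ to be a square. The differentials $s_2^2$ and $s_1s_2=d\varphi+(s_2-v_0)s_1$ are exact, and $s_2$ has no zero on $\Sigma$. This gives (a), (b) and (c). Finally, $s_2/s_1$ restricts to $\theta$ on $Z$. It therefore separates the geometric points of an unramified fibre of $a$, which proves (d).
\end{proof}

The symmetric matrix formed by $a$, $b$ and $c$ has a differential of rank one, and this property is preserved by inversion. This is a case of the classical action of $\mathrm{Sp}_4$ on null curves, which appears in Bryant's study of minimal surfaces \cite{Bry}. The next lemma shows that inversion leaves only simple poles.

\begin{lem}\label{inversion}
The primitives $a,b,c$ in Lemma~\ref{pair} can be chosen so that $\Delta=ac-b^2$ is nonzero and the following hold.
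\begin{enumerate}
\item The divisor of zeros $D$ of $\Delta$ is reduced, with $\deg D\geq2N_1-1$ and $\disc(D)=1$.
\item The sections
\[
\tilde s_1=\frac{cs_1-bs_2}{\Delta},\qquad\tilde s_2=\frac{as_2-bs_1}{\Delta}
\]
are linearly independent global sections of $L(D)$ with no common zero.
\end{enumerate}
\end{lem}

\begin{proof}
The polar divisors of $a$, $b$ and $c$ are respectively
\[
(2N_1-1)E_1,\qquad(N_1-1)E_1+(N_2-1)E_2,\qquad(2N_2-1)E_2 .
\]
We adjust the three constants of integration in turn. Each condition excludes only finitely many values in $k$. First choose $c$ so that its divisor of zeros $E_0$ is reduced and disjoint from $E_1$. Then choose $b$ with no zero on $E_0$. The function $q=a-b^2/c$ satisfies
\[
dq=\Bigl(s_1-\frac bc\,s_2\Bigr)^2 .
\]
The function $b^2/c$ has order $-1$ along $E_0$, order $2-2N_1$ along $E_1$ and order $1$ along $E_2$. So $q$ is an odd cover with polar divisor $E_0+(2N_1-1)E_1$, and it agrees with $a$ on $E_2$. Finally choose $a$ with no zero on $E_2$ and such that $q$ is unramified over $0$.

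Since $\Delta=cq$, we find that $D=q^{-1}(0)$ is reduced and disjoint from $E_1\cup E_2$, and that
\[
\dv(\Delta)=D-(2N_1-1)E_1-(2N_2-1)E_2 .
\]
This gives the bound on $\deg D$. By Lemma~\ref{pair}(c), we may apply Lemma~\ref{disc} to the fibres of $q$ and of $c$ above $0$ and $\infty$, and to the fibres $E_1$ and $E_2$ of $f_0$. We obtain
\begin{align*}
\disc(D)=\delta(q)&=\disc(E_1)\disc(E_0)=\disc(E_1)\,\delta(c)\\
&=\disc(E_1)\disc(E_2)=\delta(f_0)^2=1 .
\end{align*}
This proves (1).

For (2), we compute $m_P=\min(\ord_P\tilde s_1,\ord_P\tilde s_2)$ at each geometric point $P$, the orders being taken in $L$. We must show that $m_P=-1$ on $D$ and $m_P=0$ elsewhere.

Outside $D\cup E_1\cup E_2$, the pair $(\tilde s_1,\tilde s_2)$ is obtained from $(s_1,s_2)$ by a matrix that is regular and invertible. So $m_P=0$ by Lemma~\ref{pair}(b).

At a point of $D$, the differential
\[
d\Delta=s_1(cs_1-bs_2)+s_2(as_2-bs_1)
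\]
does not vanish. Hence the numerators of $\tilde s_1$ and $\tilde s_2$, which are regular there, do not both vanish. So $m_P=-1$.

At a point of $E_1$, write $N=N_1$. Choose a formal coordinate $z$ and a formal generator of $L$ with square $dz$. Then $s_1=\alpha z^{-N}+\cdots$ and $s_2=\beta+\cdots$ with $\alpha\beta\neq0$. The function $c$ is a unit, and
\[
a=-\frac{\alpha^2}{2N-1}\,z^{1-2N}+\cdots,\qquad b=-\frac{\alpha\beta}{N-1}\,z^{1-N}+\cdots .
\]
So $cs_1-bs_2$ has order $-N$, while
\[
as_2-bs_1=\alpha^2\beta\Bigl(\frac1{N-1}-\frac1{2N-1}\Bigr)z^{1-2N}+\cdots
\]
has order exactly $1-2N$. As $\Delta$ also has order $1-2N$, the sections $\tilde s_1$ and $\tilde s_2$ have orders $N-1$ and $0$. Thus $m_P=0$. Since these two orders differ, the sections are linearly independent. At a point of $E_2$ the function $a$ is a unit, and the same computation applies with the indices exchanged.
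\end{proof}

\begin{proof}[Proof of Theorem~\ref{triple}]
Keep the notation of Lemmas~\ref{pair} and~\ref{inversion}, and set
\[
S=\begin{pmatrix}a&b\\ b&c\end{pmatrix},\qquad
\begin{pmatrix}\tilde a&\tilde b\\ \tilde b&\tilde c\end{pmatrix}=-S^{-1}.
\]
We have $dS=(s_is_j)_{i,j}$ and $d(-S^{-1})=S^{-1}(dS)S^{-1}$, and $S^{-1}$ sends the column vector $(s_1,s_2)$ to $(\tilde s_1,\tilde s_2)$. Therefore
\begin{equation}\label{dtilde}
d\tilde a=\tilde s_1^{\,2},\qquad d\tilde b=\tilde s_1\tilde s_2,\qquad d\tilde c=\tilde s_2^{\,2}.
\end{equation}
For $t\in k$, put $f_t=\tilde a+2t\tilde b+t^2\tilde c$, so that $df_t=(\tilde s_1+t\tilde s_2)^2$. We show that $f_t$ has the required properties for all but finitely many $t$.

\textit{Step 1: ramification.} By Lemma~\ref{inversion}(2), the function $\pi=-\tilde s_1/\tilde s_2$ is nonconstant, and $\pi^{*}(t)$ is the divisor of zeros of $\tilde s_1+t\tilde s_2$ as a section of $L(D)$. Hence
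\[
\dv(df_t)=2\pi^*(t)-2D .
\]
For all but finitely many $t$, the divisor $\pi^*(t)$ is reduced and disjoint from $D$. By \eqref{orddf}, the cover $f_t$ then has polar divisor $D$, has ramification index $3$ at the points of $\pi^*(t)$, and is unramified elsewhere. Its degree $n=\deg D$ is at least $2N_1-1$.

\textit{Step 2: branch cycles.} Set $\psi=\tilde a+2\pi\tilde b+\pi^2\tilde c$. This function agrees with $f_t$ on $\pi^*(t)$. From \eqref{dtilde} and the relation $\tilde s_1+\pi\tilde s_2=0$, we get
\[
d\psi=2(\tilde b+\pi\tilde c)\,d\pi,\qquad d(\tilde b+\pi\tilde c)=\tilde c\,d\pi .
\]
The field $\overline k(\pi,\psi)$ is algebraic over $\overline k(\pi)$, so it is stable under $d/d\pi$. Hence it contains $\tilde c$, $\tilde b$ and $\tilde a$. It therefore contains $a$ and $b$, and also $db/da=s_2/s_1$. By Lemma~\ref{pair}(d), it equals $\overline k(X)$.

So $(\pi,\psi)$ maps $X_{\overline k}$ birationally onto its image. For all but finitely many $t$, the function $\psi$ thus takes distinct values at the geometric points of $\pi^*(t)$. For such $t$, the ramification points of $f_t$ lie in distinct fibres, and every branch cycle is a $3$-cycle.

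\textit{Step 3: monodromy.} The geometric monodromy group of $f_t$ is transitive and generated by $3$-cycles, so it is $\fA_n$; see for instance \cite[\S2.2]{Fri}. The fibre of $f_t$ above $\infty$ is the reduced divisor $D$. By Lemmas~\ref{disc} and~\ref{inversion}(1), we have $\delta(f_t)=\disc(D)=1$. So the arithmetic monodromy group is contained in $\fA_n$, and hence equals it.
\end{proof}

\section{Application to curves over number fields}

We now combine Theorems~\ref{exact} and~\ref{triple}.

\begin{proof}[Proof of Theorem~\ref{main}]
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii) are clear. If $f_0$ is an odd cover, then by \S\ref{sec:theta} the differential $df_0$ is the square of a rational section of a theta characteristic. So (ii) implies (i), and by Theorem~\ref{triple} it also implies (iv). None of this uses \eqref{U}.

Now assume \eqref{U}, and let $L$ be a theta characteristic with a nonzero rational section $\sigma_0$. Theorem~\ref{exact}(2), applied to $\eta=\sigma_0^2$, gives $f_0\in F$ and $y\in F^\times$ with $df_0=(y\sigma_0)^2$. Theorem~\ref{triple} then provides covers $f$ as in (iv), with $df$ the square of a rational section of $L$. In particular $\cO_X(\frac12\dv df)\simeq L$.
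\end{proof}

The criterion is easy to check for several classical families.

\begin{cor}\label{examples}
Let $k$ be a number field. Each of the following curves has triply ramified covers over $k$, of arbitrarily large degree $n$, with arithmetic and geometric monodromy group $\fA_n$:
\begin{enumerate}
\item a curve of genus one, with or without a rational point;
\item a smooth plane curve of odd degree;
\item a double cover of $\PP^1_k$ that has odd genus or a rational ramification point.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{main}, it suffices to check that $\Omega_X$ is a square. In case (1) it is trivial. In case (2) it is $\cO_X(d-3)$, where the degree $d$ is odd. In case (3) it is $\mathcal H^{\otimes(g-1)}$, where $g$ is the genus and $\mathcal H$ is the pullback of $\cO_{\PP^1}(1)$. This is a square if $g$ is odd. If $P$ is a rational ramification point, then $\mathcal H\simeq\cO_X(2P)$ is itself a square.
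\end{proof}

\begin{thebibliography}{FMNP21}

\bibitem[AP05]{AP}
M.~Artebani and G.~P. Pirola, \emph{Algebraic functions with even monodromy}, Proc. Amer. Math. Soc. \textbf{133} (2005), 331--341.

\bibitem[BCR98]{BCR}
J.~Bochnak, M.~Coste and M.-F. Roy, \emph{Real algebraic geometry}, Ergeb. Math. Grenzgeb. (3), vol.~36, Springer, 1998.

\bibitem[BP04]{BP}
S.~Brivio and G.~P. Pirola, \emph{Alternating groups and rational functions on surfaces}, arXiv:math/0401107.

\bibitem[Bry88]{Bry}
R.~L. Bryant, \emph{Surfaces in conformal geometry}, The mathematical heritage of Hermann Weyl, Proc. Sympos. Pure Math., vol.~48, Amer. Math. Soc., 1988, 227--240.

\bibitem[FMNP21]{FMNP}
G.~Farkas, R.~Moschetti, J.~C. Naranjo and G.~P. Pirola, \emph{Alternating Catalan numbers and curves with triple ramification}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{22} (2021).

\bibitem[FKK01]{FKK}
M.~Fried, E.~Klassen and Y.~Kopeliovich, \emph{Realizing alternating groups as monodromy groups of genus one covers}, Proc. Amer. Math. Soc. \textbf{129} (2001), 111--119.

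\bibitem[Fri10]{Fri}
M.~D. Fried, \emph{Alternating groups and moduli space lifting invariants}, Israel J. Math. \textbf{179} (2010), 57--125; arXiv:math/0611591.

\bibitem[KLW20]{KLW}
K.~S. Kedlaya, D.~Litt and J.~Witaszek, \emph{Tamely ramified morphisms of curves and Belyi's theorem in positive characteristic}, arXiv:2010.01130.

\bibitem[Lee84]{Leep84}
D.~B. Leep, \emph{Systems of quadratic forms}, J. reine angew. Math. \textbf{350} (1984), 109--116.

\bibitem[Lee13]{Leep13}
D.~B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. reine angew. Math. \textbf{679} (2013), 65--73.

\bibitem[Mes90]{Mes}
J.-F. Mestre, \emph{Extensions r\'eguli\`eres de $\QQ(T)$ de groupe de Galois $\tilde A_n$}, J. Algebra \textbf{131} (1990), 483--495.

\bibitem[Sch03]{Sch}
S.~Schr\"oer, \emph{Curves with only triple ramification}, Ann. Inst. Fourier \textbf{53} (2003), no.~7, 2225--2242.

\bibitem[Ser90]{Ser}
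J.-P. Serre, \emph{Rev\^etements \`a ramification impaire et th\^eta-caract\'eristiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 547--552.

\end{thebibliography}

\end{document}
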